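\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathbf D}
\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\vskip.4em\noindent{\it #1.}}

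\begin{document}

\title[The Yang--Mills equations in the temporal gauge]{The sharp Sobolev threshold for the Yang--Mills equations on $\R^{1+3}$ in the temporal gauge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao \cite{Tao} showed that the Yang--Mills equations on $\R^{1+3}$ in the temporal gauge are locally well-posed for small data in $H^s\times H^{s-1}$ when $s>3/4$, whereas scaling allows any $s>1/2$. We prove that the true threshold is $s=2/3$. Local well-posedness holds for data of any size when $s>2/3$, and norm inflation occurs for every non-abelian Lie algebra when $s<2/3$. The positive result is obtained by first solving the equations in the Coulomb gauge, with the transverse electric field as an unknown in place of $\pa_tA$.
\end{abstract}
\maketitle

\section{Introduction}
Equip $\R^{1+3}$ with the Minkowski metric, and fix a compact matrix group $G$ with Lie algebra $\g$. The \emph{Yang--Mills equations} for a $\g$-valued $1$-form $A_\alpha$ are
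\begin{equation}\label{YM}\tag{YM}
\D^\alpha F_{\alpha\beta}=0,\qquad F_{\alpha\beta}=\pa_\alpha A_\beta-\pa_\beta A_\alpha+[A_\alpha,A_\beta],\qquad \D_\alpha=\pa_\alpha+[A_\alpha,\cdot\,].
\end{equation}
The purpose of this paper is to determine, up to the endpoint, the exponents $s$ for which \eqref{YM} is locally well-posed in $H^s\times H^{s-1}$ in the temporal gauge $A_0=0$. The answer is $s>2/3$. Precise statements are given in \S\ref{ss:main}.

The Cauchy problem in this gauge was solved locally by Segal \cite{Seg} and globally by Eardley--Moncrief \cite{EM} for regular data. Klainerman--Machedon \cite{KM} reached the energy class $s=1$ by using local Coulomb gauges, and Oh \cite{OhYM} gave another proof by means of the Yang--Mills heat flow. Tao \cite{Tao} then obtained local well-posedness for small data with $s>3/4$. Later work includes the Lorenz gauge results of Selberg--Tesfahun \cite{ST} and Tesfahun \cite{Tes}, and Pecher's results in Fourier--Lebesgue spaces \cite{Pec}. To our knowledge, the exponent $3/4$ for $(A,F)\in H^s\times H^{s-1}$ has not been lowered in any gauge. For the Maxwell--Klein--Gordon system, whose gauge group is abelian, more is known. In the Coulomb gauge, Cuccagna's range $s>3/4$ \cite{Cuc} was extended to $s>1/2$ by Machedon--Sterbenz \cite{MS}.

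The exponent $2/3$ has a simple origin. A wave packet of frequency $\lambda$ and unit $H^s$ norm can carry a charge of size $\lambda^{1-2s}$, and it stays in a tube of width $\lambda^{-1/2}$ for unit time. In the temporal gauge, the Gauss law says that $\dv A$ is the time integral of the charge density. The packet therefore leaves a static field along the whole tube, and this field has $H^s$ norm $\lambda^{1-2s}\lambda^{s/2}$. Most of our work goes into showing that nothing worse happens. We do this in the Coulomb gauge, where two obstacles appear.

The first is that the wave equation for $A$ contains $\pa_t[A_0,A]$, while the elliptic equation for $A_0$ gains regularity only in space. We remove it with the \emph{twisted Duhamel formula}, which Oh \cite{Oh} introduced for the Chern--Simons--Higgs system. The time derivative is integrated by parts, and the covariant momentum becomes the second unknown. Here that momentum is the transverse electric field $\Pi$. As in \cite{Oh}, the elliptic equations can then be solved one after another. Moreover, $A_0$ acts in the same way on $A$ and on $\Pi$, so to leading order it is just a potential for each half-wave.

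The second obstacle is that, for $s<3/4$, the fields generated by such a packet do not belong to $L^1_tL^\infty_x$. The actions of $A_0$ and of $A\cdot\nabla$ on a wave of higher frequency cannot be estimated separately. They cancel when the wave travels parallel to the packet, and otherwise the two meet only briefly. To use this we substitute the equation for $A$ into itself, in one region of Fourier space. The substitution also brings in the self-interactions of the gauge field. We show that these are harmless for $s>2/3$, so that the argument closes in ordinary $X^{s,b}$ spaces.

\begin{remark}
The cancellation between the elliptic and hyperbolic potentials was discovered by Machedon--Sterbenz \cite{MS} in the abelian case. It is also used in the energy-critical theory on $\R^{1+4}$ \cite{KST,KrT}. The idea of passing through local Coulomb gauges to obtain a temporal gauge theorem is from \cite{KM}, and the variables $(A,\Pi)$ are classical in physics \cite{CL}.
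\end{remark}

\subsection{Basic properties of \eqref{YM}}\label{ss:basic}
The equations are invariant under the scaling $A_\alpha\mapsto RA_\alpha(Rt,Rx)$, which preserves $\dot H^{1/2}$. They are also invariant under gauge transformations
\[
A_\alpha\mapsto OA_\alpha O^{-1}-\pa_\alpha O\,O^{-1},\qquad O:\R^{1+3}\to G.
\]
Write $A=(A_1,A_2,A_3)$ and $E_j=F_{0j}$. Then \eqref{YM} consists of the Gauss law $\D^jE_j=0$ and the evolution equation $\D_0E_j=\D^kF_{kj}$.

In the temporal gauge $E=\pa_tA$, and the data $(a,e)=(A,\pa_tA)|_{t=0}$ must satisfy
\begin{equation}\label{constraint}
\pa^je_j+[a^j,e_j]=0.
\end{equation}
The triple $(A_j,E_j,F_{jk})$ solves a semilinear symmetric hyperbolic system with speed of propagation one. Hence a smooth temporal solution is determined in a light cone by its data on the base.

In the Coulomb gauge $\dv A=0$, we write $E=\Pi+\nabla f$ with $\Pi=\bP E$, where $\bP$ is the projection onto divergence-free fields. The Gauss law, the definition of $E$ and the divergence-free part of the evolution equation give
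\begin{equation}\label{YMC}\tag{YM-Coulomb}
\left\{\begin{aligned}
\Delta f+\pa^j[A_j,f]&=-[A^j,\Pi_j],\\
\Delta A_0+\pa^j[A_j,A_0]&=-\Delta f,\\
\pa_tA-\Pi&=-\bP[A_0,A],\\
\pa_t\Pi-\Delta A&=Q(A,A)+\bP[A^k,[A_k,A]]-\bP[A_0,\Pi+\nabla f],
\end{aligned}\right.
\end{equation}
where $Q(A,A')=\bP\big(2[A^k,\pa_kA']-[A^k,\nabla A'_k]\big)$.

\subsection{Main results}\label{ss:main}
Let $\cH^s=H^s\times H^{s-1}$, and let $\cD^s$ be the set of pairs $(a,e)\in\cH^s$ of $\g$-valued vector fields on $\R^3$ which satisfy \eqref{constraint}.

\begin{theorem}[Local well-posedness]\label{thm:lwp}
Let $2/3<s\le3/4$ and $R>0$. There are $T=T(s,R,G)>0$ and a Lipschitz map
\[
\{(a,e)\in\cD^s:\nrm{(a,e)}_{\cH^s}<R\}\to C([-T,T];\cH^s),\qquad (a,e)\mapsto(A,\pa_tA),
\]
such that $A$ solves \eqref{YM} in the temporal gauge, in the sense of distributions, with data $(a,e)$. For $H^\infty$ data, $A$ is the classical solution. Such data are dense in $\cD^s$, so this map is the unique continuous extension of the classical flow.
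\end{theorem}

We have restricted the statement to the exponents not covered by \cite{Tao}. The lower bound on $s$ cannot be decreased.

\begin{theorem}[Norm inflation]\label{thm:ill}
Let $\g$ be non-abelian and $0\le\sigma<2/3$. For every $\varepsilon>0$ there is $a\in C_c^\infty(\R^3)$ with $\nrm{a}_{H^\sigma}\le\varepsilon$ such that the classical temporal solution with data $(a,0)$ satisfies $\nrm{A(t)}_{H^\sigma}\ge\varepsilon^{-1}$ for some $t\in(0,\varepsilon]$. If $\sigma>1/2$, then $a$ can be supported in a ball of radius $\varepsilon$.
\end{theorem}

\begin{remark}
Along the way we prove well-posedness for small data with $s>2/3$ in the Coulomb gauge (Proposition \ref{prop:coulomb}). The growth in Theorem \ref{thm:ill} takes place in the curl-free part of $A$, so it does not exclude a Coulomb gauge theory for $1/2<s\le2/3$. We leave this open, as well as the endpoint $s=2/3$ in the temporal gauge. As in \cite{Tao}, uniqueness is asserted among limits of smooth solutions.
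\end{remark}

\subsection{Organization of the paper}
Section \ref{s:prelim} contains the function spaces, the linear theory and the estimates for products of waves. The elliptic equations are treated in Section \ref{s:ell} and the evolution equations in Section \ref{s:wave}. The two theorems are proved in Section \ref{s:proof}.

\section{Preliminaries}\label{s:prelim}
\subsection{Notations}
\begin{itemize}
\item We fix $s\in(2/3,3/4]$ and set
\[
\kappa=s-\tfrac23,\qquad \delta=\kappa/1000,\qquad b=\tfrac12+\delta,\qquad r=s-\tfrac16-2\delta .
\]
Implicit constants may depend on $s$ and $G$.
\item Latin indices run over $1,2,3$. We write $L^qL^p$ for $L^q_t(\R;L^p_x)$. The space-time Fourier transform is $\hat u(\zeta)$, $\zeta=(\tau,\xi)$, normalized so that products become convolutions.
\item The letters $\mu,\nu,\lambda$ denote dyadic numbers $\ge1$. The $P_\lambda$ are smooth Littlewood--Paley projections in $x$, with $P_1$ localizing to $|\xi|\le2$, and $u_\lambda=P_\lambda u$. By $\mu\ll\lambda$ we mean $\mu\le2^{-10}\lambda$.
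\item For a cube $c$ from a partition of $\R^3_\xi$ into equal cubes, $P_c$ has symbol $1_c$.
\item For $\mu\ls\lambda$ we put $K(\mu,\lambda)=\mu^{1/2+\delta}\min(\mu,\lambda^{1/2})$. Note that $K(\mu,\lambda)\gtrsim\mu^{1+\delta}$.
\end{itemize}
The hypothesis $s>2/3$ will often enter through the inequality
\begin{equation}\label{key}
\lambda^{1-2s}\min(\mu,\lambda^{1/2})\le\lambda^{1-2s}\mu^{1-s}\lambda^{s/2}=\mu^{1-s}\lambda^{-3\kappa/2}.
\end{equation}
We use freely the product rule $H^\alpha\cdot H^\beta\subset H^{\alpha+\beta-3/2}$, valid for $\alpha,\beta<3/2$ and $\alpha+\beta>0$.

\subsection{Function spaces}
Define
\[
\nrm{u}_{X^{\sigma,\beta}_\pm}=\nrm{\brk\xi^\sigma\brk{\tau\mp|\xi|}^\beta\hat u}_{L^2},\qquad
\nrm{u}_{X^{\sigma,\beta}}=\nrm{\brk\xi^\sigma\brk{|\tau|-|\xi|}^\beta\hat u}_{L^2},
\]
and abbreviate $X=X^{0,b}$, $X_\pm=X^{0,b}_\pm\subset X$. These norms depend only on $|\hat u|$. In a multilinear estimate we may therefore bound the symbol pointwise and replace each $\hat u$ by $|\hat u|$. We do so without comment.

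The following facts are standard \cite[\S\S2.3, 2.6]{TaoBook}. Space-time Lebesgue estimates for free waves, linear or bilinear, transfer to $X_\pm$. In particular $X\subset L^\infty L^2$ and $L^1L^2\subset X_\pm^{0,-b}$, and we have the Strichartz estimates
\begin{equation}\label{str}
X^{s,b}\subset L^qL^p\quad\text{if}\quad p<\infty,\quad \tfrac1q+\tfrac1p\le\tfrac12,\quad s>\tfrac32-\tfrac3p-\tfrac1q .
\end{equation}
By Sobolev embedding in time, $L^qL^2$ embeds into $X_\pm^{0,b-1}$ and into $H^{b-1}_tL^2_x$ for $6/5\le q\le2$.

We shall need bounds with modulation exponent $b-1$, but it is easier to work with $-b$. H\"older's inequality in Fourier space gives the following.

\begin{lemma}\label{lem:interp}
Let $n\ge1$. If $\nrm{u}_{X_\pm^{0,-b}}\le n^{-\kappa/2}$ and $\nrm{u}_{L^2L^2}\le n^{10}$, then $\nrm{u}_{X_\pm^{0,b-1}}\le n^{-\kappa/4}$. The same holds with $H_t^\beta L^2_x$ in place of $X_\pm^{0,\beta}$.
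\end{lemma}

In each application, $n$ bounds all the input frequencies except possibly one, which is then comparable to the output frequency and loses no derivative. The $L^2L^2$ hypothesis then follows at once from Bernstein's inequality, and we will not verify it each time.

For a pair $U=(A,\Pi)$ of divergence-free fields, put $\Lambda=\max(|\nabla|,1)$ and
\[
u_\pm=\tfrac12(A\mp i\Lambda^{-1}\Pi),\qquad\text{so that}\qquad A=u_++u_-,\quad \Pi=i\Lambda(u_+-u_-).
\]
Let $\cX^{\sigma,\beta}$ be the space of such pairs with norm $\sum_\pm\nrm{u_\pm}_{X_\pm^{\sigma,\beta}}$. Thus $\cX^{\sigma,0}\subset L^2_t\cH^\sigma$ with equivalent norms, and $\cX^{s,b}\subset(X^{s,b}\times X^{s-1,b})\cap C_t\cH^s$.

\subsection{Linear theory}
Consider the system
\begin{equation}\label{lin}
\pa_tA-\Pi=M,\qquad \pa_t\Pi-\Delta A=N,\qquad (A,\Pi)(0)=U_0.
\end{equation}
Although $(\pa_t^2-\Delta)A=\pa_tM+N$, the twisted Duhamel formula
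\[
A(t)=\cos t|\nabla|\,A(0)+\frac{\sin t|\nabla|}{|\nabla|}\Pi(0)+\int_0^t\Big(\cos(t-t')|\nabla|\,M+\frac{\sin(t-t')|\nabla|}{|\nabla|}N\Big)dt'
\]
involves no time derivative of $M$. Equivalently, with $\cN=(M,N)$ we have
\[
(\pa_t\mp i|\nabla|)u_\pm=\cN_\pm:=\tfrac12(M\mp i\Lambda^{-1}N),
\]
up to a bounded operator acting on the frequencies $|\xi|\le1$ of $U$. We need a version which displays the part of the solution away from the cone. Define $\cI$ by
\[
\widehat{(\cI\cN)_\pm}=\frac{1_{|\tau\mp|\xi||>1}}{i(\tau\mp|\xi|)}\,\hat\cN_\pm .
\]
It maps $\cX^{\sigma,\beta-1}$ to $\cX^{\sigma,\beta}$.

\begin{lemma}\label{lem:lin}
There is a bounded linear map $\cL$, taking divergence-free $U_0\in\cH^s$ and $\cN\in\cX^{s,b-1}$ into $\cX^{s,1}$, such that $U=\cI\cN+\cL(U_0,\cN)$ solves \eqref{lin} for $|t|\le2$.
\end{lemma}
\begin{proof}
The pair $\cI\cN\in\cX^{s,b}$ solves the system with forcing $\cN-\cN'$. The error $\cN'$ consists of the part of $\cN$ with modulation at most $1$ and the low frequency term, so $\cN'\in L^2_t\cH^s$. Let $U'$ be the solution with forcing $\cN'$ and data $U_0-\cI\cN(0)$. Set $\cL=\psi(t)U'$, where $\psi\in C_c^\infty$ equals $1$ on $[-2,2]$. By the energy inequality, both $\cL$ and its forcing lie in $L^2_t\cH^s$. This is the $\cX^{s,1}$ bound.
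\end{proof}

\subsection{Estimates for products of waves}
The first bound below is a form of the improved Strichartz estimate of Klainerman--Tataru \cite{KT}. The last one was used in \cite{Tao}.

\begin{lemma}\label{lem:cube}
If $c$ has side $\mu\ls\lambda$, then
\begin{gather}
\nrm{P_cu_\lambda}_{L^2L^\infty}\ls K(\mu,\lambda)\nrm{P_cu_\lambda}_X,\qquad\text{in particular}\quad\nrm{u_\lambda}_{L^2L^\infty}\ls\lambda^{1+\delta}\nrm{u_\lambda}_X,\label{KT}\\
\nrm{P_cu}_{L^\infty_xL^2_t}\ls\mu\nrm{P_cu}_X,\qquad \nrm{u_\lambda}_{L^4_xL^2_t}\ls\lambda^{1/4}\nrm{u_\lambda}_X.\label{rev}
\end{gather}
\end{lemma}
\begin{proof}
For $\lambda\gtrsim\mu^2$, \eqref{KT} is Bernstein's inequality. Otherwise we use the bound
\[
\nrm{e^{\pm it|\nabla|}P_cP_\lambda}_{L^2\to L^qL^\infty}\ls_q\mu^{3/2}(\lambda/\mu^2)^{1/q},\qquad q>2,
\]
from \cite[Appendix A]{KT}. Transfer it to $X$, take $q$ close to $2$, apply H\"older on unit time intervals, and sum the squares over the intervals.

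For \eqref{rev}, write a free wave as $\int_0^\infty e^{\pm it\rho}\int_{|\xi|=\rho}e^{ix\cdot\xi}g(\xi)\,dS\,d\rho$ and use Plancherel in $t$. The first bound follows from Cauchy--Schwarz, since a sphere meets $c$ in area $O(\mu^2)$. The second follows from Minkowski's inequality and the Stein--Tomas theorem, by which the extension operator of the sphere of radius $\rho$ maps $L^2$ to $L^4$ with norm $C\rho^{1/4}$.
\end{proof}

In $P_\mu(uv)$, each cube of side $\mu$ interacts with $O(1)$ others. Also, the products $P_cu\cdot v_\mu$ are almost orthogonal. Summing over cubes at fixed time, we get from \eqref{KT}, for $\mu\ls\lambda\sim\lambda'$ and $(p,q)\in\{(1,2),(2,\infty)\}$,
\begin{align}
\nrm{P_\mu(u_\lambda v)}_{L^pL^2}+\nrm{u_\lambda v_\mu}_{L^pL^2}&\ls K(\mu,\lambda)\nrm{u_\lambda}_X\nrm{v}_{L^qL^2},\label{B2}\\
\nrm{P_\mu(u_\lambda v_{\lambda'})}_{L^1L^\infty}&\ls K(\mu,\lambda)^2\nrm{u_\lambda}_X\nrm{v_{\lambda'}}_X.\label{B3}
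\end{align}

Next we recall the usual relation between angles and modulations.

\begin{lemma}\label{lem:angle}
Let $\zeta_1+\zeta_2+\zeta_3=0$ and $d_i=||\tau_i|-|\xi_i||$. Then
\[
|\xi_1\times\xi_2|^2\ls(\max|\xi_i|)^2(\min|\xi_i|)(d_1+d_2+d_3).
\]
\end{lemma}
\begin{proof}
Let $x\le y\le z$ be the three lengths $|\xi_i|$. By Heron's formula,
\[
4|\xi_1\times\xi_2|^2=(x+y+z)(y+z-x)(x+z-y)(x+y-z).
\]
The third factor is at most $2x$. The fourth equals $\min|x\pm y\pm z|$, which is at most $d_1+d_2+d_3$ because $\sum\tau_i=0$.
\end{proof}

The following lemma quantifies the fact that transversal waves meet only briefly.

\begin{lemma}\label{lem:quad}
Let $u_i\in X_{\iota_i}$, $1\le i\le4$, with signs $\iota_i$ such that $\iota_3=\iota_4$. Suppose that $u_1,u_2$ have frequency $\sim\nu$, that $u_3,u_4$ have frequency $\sim\lambda$, and that $\mu\ll\nu,\lambda$. Put $v_i=\iota_i\xi_i/|\xi_i|$ and $\zeta_4=\zeta_1+\zeta_2+\zeta_3$. Then
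\[
\int_{|\zeta_1+\zeta_2|\le5\mu}|v_2-v_3|\prod_{i=1}^4|\hat u_i(\zeta_i)|\,d\zeta_1d\zeta_2d\zeta_3\ls\mu^{2+2\delta}\prod_{i=1}^4\nrm{u_i}_{X_{\iota_i}}.
\]
\end{lemma}
\begin{proof}
By Cauchy--Schwarz in each of the pairs $(1,2)$ and $(3,4)$, we may assume that $u_i$ has spatial frequencies in one cube $c_i$ of side $\mu$, where $c_1$ is within $O(\mu)$ of $-c_2$ and $c_4$ is within $O(\mu)$ of $c_3$. We also assume $\hat u_i\ge0$ and $\nrm{u_i}_{X_{\iota_i}}=1$. Each $v_i$ varies by $O(\vartheta)$ on $c_i$, where $\vartheta=\mu/\min(\nu,\lambda)$. Let $\gamma$ be the value of $|v_2-v_3|$ at the centres of the cubes.

\step{Case 1: $\gamma\ls\vartheta$}
Put the pair of lower frequency in $L^2L^\infty$ and the other pair in $L^\infty L^2$. This gives $\vartheta K(\mu,\min(\nu,\lambda))^2\le\mu^{2+2\delta}$.

\step{Case 2: $\iota_1=\iota_2$}
Since $|\tau_1+\tau_2|\le5\mu$, one of $u_1,u_2$ may be restricted to modulations $\gtrsim\nu$. By Bernstein its $L^2L^\infty$ norm is then $O(\mu^{3/2}\nu^{-1/2})$. The other has $L^2L^\infty$ norm $O(\mu^{1/2+\delta}\nu^{1/2})$, and we put $u_3,u_4$ in $L^\infty L^2$.

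\step{Case 3: $\iota_1=-\iota_2$ and $\gamma\ge C\vartheta$ with $C$ large}
For fixed $\xi$, the function $\xi_2\mapsto\iota_2|\xi_2|+\iota_3|\xi-\xi_2|$ has gradient $v_2-v_3$. On the convex set $c_2\cap(\xi-c_3)$, its derivative in one fixed direction is $\gtrsim\gamma$. Hence
\[
\sup_{\tau,\xi}\int_{c_2\cap(\xi-c_3)}\delta_0\big(\tau-\iota_2|\xi_2|-\iota_3|\xi-\xi_2|\big)\,d\xi_2\ls\mu^2/\gamma,
\]
where $\delta_0$ is the Dirac mass. Cauchy--Schwarz for free waves and the transfer principle give $\nrm{u_2u_3}_{L^2L^2}\ls\mu\gamma^{-1/2}$. Since $v_1=v_2+O(\vartheta)$ and $v_4=v_3+O(\vartheta)$, the same bound holds for $u_1u_4$. The integral is at most $C\gamma\nrm{u_2u_3}_{L^2L^2}\nrm{u_1u_4}_{L^2L^2}\ls\mu^2$.
\end{proof}

\section{Estimates for $A_0$}\label{s:ell}
In this section and the next, $U=(A,\Pi)$ lies in a small ball of $\cX^{s,b}$. Every expression we estimate is a multilinear form in $U$ or a convergent series of such forms, and the proofs do not require the arguments to be equal. The resulting maps are therefore analytic. Inside the proofs we omit the powers of $\nrm U:=\nrm{U}_{\cX^{s,b}}$.

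\subsection{Structure of the elliptic equations}
Set
\[
\varphi=\Delta^{-1}[A^j,\Pi_j],\qquad \cR_Ah=\Delta^{-1}\pa^j[A_j,h].
\]
Because $\Pi$ is an unknown of the system, the first equation of \eqref{YMC} does not involve $A_0$. We solve first for $f$ and then for $A_0$:
\begin{equation}\label{hier}
f=-(1+\cR_A)^{-1}\varphi,\qquad A_0=(1+\cR_A)^{-2}\varphi .
\end{equation}
These functions are measured in the norm
\[
\nrm{h}_{\cE}=\nrm{\nabla h}_{L^2H^{s-1/2}}+\nrm{\nabla h}_{L^\infty H^{-1/6}} .
\]
We normalize $h$ by $P_1h(t)\in L^6$, so that $\nrm{h_\mu}_{L^\infty_x}\ls\mu^{1/2}\nrm{\nabla h_\mu}_{L^2_x}$ for all $\mu\ge1$. We have $\nabla\cR_Ah=(1-\bP)[A,h]$, and the product rule gives
\[
\nrm{[A,h]}_{H^\sigma}\ls\nrm A_{H^s}\nrm{\nabla h}_{H^\sigma},\qquad|\sigma|\le1/4 .
\]
Thus $\cR_A$ has small norm on $\cE$, and the inverses in \eqref{hier} are Neumann series, taken at each fixed time.

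\subsection{Multilinear estimates}
Let $\varphi^\nu$ be the sum of the terms $\Delta^{-1}[A^j_{\nu_1},(\Pi_{\nu_2})_j]$ with $\max(\nu_1,\nu_2)=\nu$. Then $P_\mu\varphi^\nu=0$ unless $\mu\ls\nu$.

\begin{lemma}\label{lem:phi}
We have
\begin{align}
\nrm{\nabla P_\mu\varphi^\nu}_{L^\infty L^2}&\ls\mu^{1/2}\nu^{1-2s}\nrm U^2,\label{phi1}\\
\nrm{\nabla P_\mu\varphi^\nu}_{L^2L^2}&\ls\mu^{-1}K(\mu,\nu)\nu^{1-2s}\nrm U^2,\label{phi2}\\
\nrm{P_\mu\varphi^\nu}_{L^1L^\infty}&\ls\nu^{-1/3}\nrm U^2\qquad\text{if }\mu\sim\nu,\label{phi3}
\end{align}
and $\sum_{\mu,\nu}\nrm{P_\mu\varphi^\nu}_{\cE}\ls\nrm U^2$. At fixed time, $(a,e)\mapsto\nabla\Delta^{-1}[a^j,e_j]$ is a bounded bilinear map from $H^s\times H^{s-1}$ to $H^{-1/6}$.
\end{lemma}
\begin{proof}
For $\mu=1$, put the product in $L^1_x$, and note that $\nabla\Delta^{-1}P_1:L^1\to L^2$ and $\Delta^{-1}P_1:L^1\to L^\infty$ are bounded.

For $1<\mu\ll\nu$, both inputs have frequency $\sim\nu$, and their product has $L^1_x$ norm $O(\nu^{1-2s})$. So \eqref{phi1} follows from Bernstein, and \eqref{phi2} follows from \eqref{B2}.

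For $1<\mu\sim\nu$, put the input of higher frequency in $L^\infty L^2$. Put the other in $L^\infty L^\infty$ by Bernstein, or in $L^2L^\infty$ by \eqref{KT}. The product then has norm $O(\nu^{5/2-2s})$ or $O(\nu^{2-2s+\delta})$ respectively, which gives \eqref{phi1} and \eqref{phi2}. Putting both inputs in $L^2L^\infty$ bounds the left side of \eqref{phi3} by $\nu^{1-2s+2\delta}\le\nu^{-1/3}$.

By \eqref{key}, $\nrm{P_\mu\varphi^\nu}_{\cE}\ls\nu^{-3\kappa/2+\delta}$, which is summable. The proof of \eqref{phi1} was carried out at fixed time, which gives the last assertion.
\end{proof}

Let $H(h,u)=[h,u]-\sum_{\mu\ll\lambda}[h_\mu,u_\lambda]$ be the bracket with its low-high part removed.

\begin{lemma}\label{lem:H}
Let $\sigma\in\{s,s-1\}$ and $\nrm h_{\cE}=\nrm u_{X^{\sigma,b}}=1$. Then
\begin{equation}\label{Hbound}
\nrm{P_\mu H(h,u)}_{L^1L^2}\ls\mu^{-\sigma+1/2-s+\delta},\qquad \nrm{P_\mu H(h,u)}_{L^2L^2}\ls\mu^{-\sigma+1/6+\delta}.
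\end{equation}
Consequently $H(h,u)$ is bounded in $L^{6/5}H^\sigma\cap L^2H^{\sigma-1/6-2\delta}$. The same bounds hold with $\sigma=s$ for $\nabla\cR_Ah$, when $\dv A=0$ and $\nrm A_{X^{s,b}}=1$.
\end{lemma}
\begin{proof}
The terms with $h_1$ involve only bounded frequencies, and $h_1\in L^2L^\infty\cap L^\infty L^\infty$. For $\nu>1$ we have $\nrm{h_\nu}_{L^2L^2}\ls\nu^{-s-1/2}$ and $\nrm{h_\nu}_{L^\infty L^2}\ls\nu^{-5/6}$. Consider the terms $P_\mu[h_\nu,u_\lambda]$ with $\lambda\ls\nu$. Use \eqref{B2} if $\lambda\sim\nu$. If $\lambda\ll\nu$, then $\mu\sim\nu$ and we use \eqref{KT}. The sum over $\lambda$ has $L^pL^2$ norm at most
\[
C\mu^{1/2+\delta}\nu^{1/2-\sigma}\nrm{h_\nu}_{L^qL^2},\qquad (p,q)\in\{(1,2),(2,\infty)\}.
\]
Since $\sigma+s>0$ and $\sigma+1/3>0$, we can sum over $\nu\gtrsim\mu$, and we obtain \eqref{Hbound}. Interpolation gives $\nrm{P_\mu H}_{L^{6/5}L^2}\ls\mu^{-\sigma-1/18}$.

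For the last assertion, write
\[
\nabla\cR_Ah=-(1-\bP)H(h,A)+\sum_{\mu\ll\lambda}\nabla\Delta^{-1}[A^j_\lambda,\pa_jh_\mu].
\]
By \eqref{B2}, a summand has $L^pL^2$ norm $O(\lambda^{-1/2-s}\mu^{1/2+\delta}\nrm{\nabla h_\mu}_{L^qL^2})$. The sum over $\mu\ll\lambda$ is $O(\lambda^{1/2-2s+\delta})$ for $q=2$ and $O(\lambda^{1/6-s+\delta})$ for $q=\infty$, as required.
\end{proof}

We can now isolate the only part of $A_0$ which fails to be in $L^1L^\infty$.

\begin{lemma}\label{lem:A0}
We have $\nrm f_{\cE}+\nrm{A_0}_{\cE}\ls\nrm U^2$. Write $P_\mu A_0=\varphi^h_\mu+\varphi^r_\mu$, where $\varphi^h_\mu=\sum_{\nu\gg\mu}P_\mu\varphi^\nu$. Then
\[
\nrm{\varphi^h_\mu}_{\cE}+\mu^{1/6}\nrm{\varphi^r_\mu}_{L^{6/5}L^\infty}+\mu^{-1/6}\nrm{\varphi^r_\mu}_{L^2L^\infty}\ls\nrm U^2 .
\]
\end{lemma}
\begin{proof}
The $\cE$ bounds follow from Lemma \ref{lem:phi} and \eqref{hier}. They imply $\nrm{\varphi^r_\mu}_{L^\infty L^\infty}\ls\mu^{2/3}$. By \eqref{hier}, $A_0-\varphi=\cR_Ah$ with $h\in\cE$. So \eqref{phi3}, Lemma \ref{lem:H} and Bernstein give $\nrm{\varphi^r_\mu}_{L^1L^\infty}\ls\mu^{-1/3}$. Now interpolate.
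\end{proof}

The next estimate is what allows us to return to the temporal gauge.

\begin{lemma}\label{lem:time}
We have $\nrm{\nabla A_0}_{H^{b-1}_tH^s_x}\ls\nrm U^2$.
\end{lemma}
\begin{proof}
The term $\nabla(A_0-\varphi)$ lies in $L^{6/5}H^s$ by Lemma \ref{lem:H}, and $\nabla P_1\varphi\in L^2L^2$. It remains to treat $P_\mu\varphi^\nu$ with $\mu>1$. Let $u,u'$ have unit $X$ norm and frequencies $\nu$ and $\nu'\le\nu$. By Lemma \ref{lem:interp}, it suffices to prove
\begin{equation}\label{timegoal}
\mu^{s-1}\nu^{1-s}(\nu')^{-s}\nrm{P_\mu(uu')}_{H^{-b}_tL^2_x}\ls\nu^{-\kappa}.
\end{equation}
Note that $L^2_xL^1_t$ and $L^1L^2$ embed into $H_t^{-b}L^2_x$.

\step{Case 1: $\nu'\sim\nu$}
The second bound in \eqref{rev} gives $\nrm{P_\mu(uu')}_{L^2_xL^1_t}\ls\nu^{1/2}$. Alternatively, decompose into cubes of side $\mu$ and put $u'$ in $L^2L^2$. The first bound in \eqref{rev} then gives $O(\mu)$. Hence \eqref{timegoal} follows from \eqref{key}.

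\step{Case 2: $\nu'\ll\nu\sim\mu$}
Either the output has time frequency $\gtrsim\nu$, or one of the inputs has modulation $\gtrsim\nu$. In the first situation we gain $\nu^{-1/2}$ and estimate the product in $L^2L^2$. In the second, that input has $L^2L^2$ norm $O(\nu^{-1/2})$, and we estimate the product in $L^1L^2$. By \eqref{KT} and \eqref{B2}, the left side of \eqref{timegoal} is at most a constant times
\[
(\nu')^{-s}\nu^{-1/2}K(\nu',\nu)=(\nu')^{1/2+\delta-s}\min(\nu'\nu^{-1/2},1)\le\nu^{-1/12}\le\nu^{-\kappa}.\qedhere
\]
\end{proof}

\section{Estimates for $(A,\Pi)$}\label{s:wave}
\subsection{Structure of the evolution equations}
The last two equations of \eqref{YMC} have the form \eqref{lin} with $\cN=\cQ(U)+\cC(U)$. Here $\cQ(U)=(0,Q(A,A))$, and $\cC(U)$ collects the terms of degree at least three. Each of $\cC$ and $\cQ$ contains one dangerous piece. In $\cC$ it is
\[
\cC^h(U)=-\sum_{\mu\ll\lambda}\big(\bP[\varphi^h_\mu,A_\lambda],\ \bP[\varphi^h_\mu,\Pi_\lambda]\big).
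\]

To describe the piece of $\cQ$, consider a field with frequency $(\omega,\eta)$ in the support of $P_\mu$. Let it act on a half-wave of sign $\pm$ with frequency $(\tau,\xi)$, $|\xi|\sim\lambda\gg\mu$. The output frequency is $(\tau',\xi')=(\tau+\omega,\xi+\eta)$. When the output has the same sign as the input, set
\[
d=\big||\omega|-|\eta|\big|,\qquad \ell=\brk{\tau\mp|\xi|}+\brk{\tau'\mp|\xi'|},\qquad v=\pm\frac{\xi}{|\xi|},\qquad \theta=|\bP_\eta v|,
\]
where $\bP_\eta$ is the orthogonal projection onto $\eta^\perp$. Lemma \ref{lem:angle} gives
\begin{equation}\label{theta}
1+\mu\theta^2\ls d+\ell .
\end{equation}
Define
\[
\Omega_\mu^\pm=\{d>\mu^{1/3}\ell\}.
\]
Since $|\omega|\le|\eta|+\ell$, we always have $d\le\max(|\eta|,\ell)$. Therefore
\begin{equation}\label{onOmega}
2\mu^{1/3}<d\le|\eta|\quad\text{and}\quad\theta\ls(d/\mu)^{1/2}\qquad\text{on }\Omega_\mu^\pm .
\end{equation}
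In particular $\Omega^\pm_1$ does not meet the support of $P_1$.

For a pair $W$ with first component $B$, define $\cT(W,U)$ through its half-wave components:
\begin{equation}\label{T}
\hat\cT_\pm(\tau',\xi')=\sum_{\mu\ll\lambda}\int1_{\Omega^\pm_\mu}\frac{|\xi|}{|\xi'|}\,\bP_{\xi'}\big[v\cdot\hat B_\mu(\omega,\eta),\ \widehat{P_\lambda u_\pm}(\tau,\xi)\big]\,d\omega\,d\eta .
\end{equation}
Then $\cT(U,U)$ is exactly the contribution of the regions $\Omega^\pm_\mu$ to $\sum_{\mu\ll\lambda}(0,2\bP[A_\mu^k,\pa_kA_\lambda])$. Like $\cI$, the operator $\cT$ respects complex conjugation, so it preserves $\g$-valued pairs.

We shall not estimate $\cT(U,U)$ directly. By Lemma \ref{lem:lin}, a solution has the form $U=\cI\cQ(U)+W$, where $W$ has one full modulation derivative. We will insert this into the first argument of $\cT$.

\subsection{Multilinear estimates}

\begin{lemma}\label{lem:C}
We have $\nrm{\cC(U)}_{\cX^{r,0}}+\nrm{\cC(U)-\cC^h(U)}_{\cX^{s,b-1}}\ls\nrm U^3$.
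\end{lemma}
\begin{proof}
\step{The term $[A^k,[A_k,A]]$}
With $\frac1p=\frac23-\frac\kappa3$, \eqref{str} gives $A\in L^6L^{3p}$. So this term lies in $L^2L^p\subset L^2H^{s-7/6}$. With $\frac1p=\frac12+\frac{1-s}3$, \eqref{str} gives $A\in L^4L^{3p}$, because $s>5/8$. So the term also lies in $L^{4/3}L^p\subset L^{4/3}H^{s-1}$.

\step{The term $[A_0,\nabla f]$}
By the product rule and Lemma \ref{lem:A0}, it lies in $L^2H^{s-7/6}\cap L^1H^{2s-3/2}$. Hence it also lies in $L^{4/3}H^{s-1}$.

\step{The terms $[A_0,u]$, where $u=A$, $\sigma=s$ or $u=\Pi$, $\sigma=s-1$}
Lemma \ref{lem:H} handles $H(A_0,u)$. By Lemma \ref{lem:A0}, $\sum_{\mu\ll\lambda}[\varphi_\mu^r,u_\lambda]$ lies in $L^{6/5}H^\sigma\cap L^2H^{\sigma-1/6}$.

It remains to bound $\cC^h$ in $\cX^{r,0}$. For this it is enough to show
\[
\sum_{\mu\ll\lambda}\sum_{\nu\gg\mu}\nrm{[P_\mu\varphi^\nu,u_\lambda]}_{L^2L^2}\ls\lambda^{1/6}\nrm{u_\lambda}_X .
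\]
By \eqref{phi2}, $\nrm{P_\mu\varphi^\nu}_{L^2L^\infty}\ls\mu^\delta\min(\mu,\nu^{1/2})\nu^{1-2s}$. We use this when $\mu=1$ or $\nu\le\lambda$. When $\mu>1$ and $\nu>\lambda$, \eqref{B2} and \eqref{phi1} give instead the factor $\mu^\delta\lambda^{1/2}\nu^{1-2s}$. Both sums are $O(\lambda^{3/2-2s+\delta})$, and $3/2-2s+\delta<1/6$.
\end{proof}

\begin{lemma}\label{lem:Q}
We have $\nrm{\cQ(U)-\cT(U,U)}_{\cX^{s,b-1}}\ls\nrm U^2$.
\end{lemma}
\begin{proof}
In view of Lemma \ref{lem:interp}, we pair a dyadic piece of $Q$ with a divergence-free half-wave in $X_\pm$. Normalize the three half-waves, and call the resulting integral $I$. Let $\mu$ be the smallest dyadic frequency. The other two are comparable to some $\lambda$.

In each term of $I$, one of the three divergence-free fields is contracted with the frequency of another. If that field has frequency $\xi_i$, the symbol is $O(|\xi_1\times\xi_2|/|\xi_i|)$. By Lemma \ref{lem:angle}, and trivially for $\mu=1$, the symbol is therefore
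\[
O\Big(\lambda\mu^{-1/2}\sum_i\brk{d_i}^{1/2}\Big).
\]
Put the factor that absorbs $\brk{d_i}^{1/2}$ in $L^2L^2$, and apply \eqref{KT} or \eqref{B2} to the other two. This gives
\begin{equation}\label{Igen}
|I|\ls\lambda\mu^{-1/2}K(\mu,\lambda)=\lambda\mu^\delta\min(\mu,\lambda^{1/2}).
\end{equation}

\step{Case 1: the inputs have comparable frequencies}
The output has frequency $\sim\mu$, so the Sobolev weights contribute $\mu^{s-1}\lambda^{-2s}$. By \eqref{key} and \eqref{Igen} we gain $\lambda^{-3\kappa/2+\delta}$. Lemma \ref{lem:interp} applies with $n=\lambda$, and the pieces can be summed.

\step{Case 2: one input has frequency $\mu\ll\lambda$}
The weights now contribute $\mu^{-s}\lambda^{-1}$. It suffices to show that
\begin{equation}\label{Igoal}
|I|\ls\lambda\mu^{2/3+\delta}
\end{equation}
once $\cT(U,U)$ has been removed. Indeed, we then apply Lemma \ref{lem:interp} with $n=\mu$ and sum in $\lambda$ by orthogonality.

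If the contracted field has high frequency, the symbol gains a factor $\mu/\lambda$ over the bound above. Then $|I|\ls\mu^{1+\delta}\lambda^{1/2}$, which is enough. Only $2\bP[A^k_\mu,\pa_kA_\lambda]$ is left.

Suppose the high frequency input and the output have opposite signs. Then one of the three modulations is $\gtrsim\lambda$. The symbol is $O(\lambda)$, so $|I|\ls\lambda^{1/2}K(\mu,\lambda)\le\lambda\mu^{1/2+\delta}$.

Suppose they have the same sign. Then we are outside $\Omega^\pm_\mu$, and by \eqref{theta} the symbol is $O(\lambda\theta)=O(\lambda\mu^{-1/3}\ell^{1/2})$. Absorb $\ell^{1/2}$ into a high frequency factor, and put $A_\mu$ in $L^2L^\infty$. This gives \eqref{Igoal}.
\end{proof}

\begin{lemma}\label{lem:W}
We have $\nrm{\cT(W,U)}_{\cX^{s,0}}\ls\nrm W_{\cX^{r,1}}\nrm U$.
\end{lemma}
\begin{proof}
Since $\dv B=0$, \eqref{onOmega} gives $|v\cdot\hat B_\mu|\ls(d/\mu)^{1/2}1_{d\le2\mu}|\hat B_\mu|$ on $\Omega^\pm_\mu$. The right side is the Fourier transform of a function whose $X$ norm is $O(\mu^{-1/2+\delta-r}\nrm W_{\cX^{r,1}})$. By \eqref{KT}, its $L^2L^\infty$ norm is $O(\mu^{-\kappa+4\delta}\nrm W_{\cX^{r,1}})$. Put $P_\lambda u_\pm$ in $L^\infty L^2$ and sum.
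\end{proof}

We come to the main estimate, in which the two dangerous pieces are treated together.

\begin{proposition}\label{prop:main}
We have $\nrm{\cC^h(U)+\cT(\cI\cQ(U),U)}_{\cX^{s,b-1}}\ls\nrm U^3$.
\end{proposition}
\begin{proof}
The terms with $\mu=1$ come only from $\cC^h$, and they are bounded because $\varphi^h_1\in L^2L^\infty$. Fix $1<\mu\ll\lambda$. Let $u$ be the input half-wave of frequency $\lambda$, and let $z$ be a test half-wave for the output, both of unit norm in their spaces $X_\pm$. We will split the pairing into pieces of size $O(\mu^{-\kappa/2})$, and pieces of size $O(\nu^{-\kappa})$ in which the two other inputs have frequency at most $\nu$, where $\nu\gtrsim\mu$. Lemma \ref{lem:interp} and orthogonality in $\lambda$ then complete the proof.

\step{Step 1: two acceptable symbols}
We claim that
\begin{equation}\label{acc}
\int m\,|\hat\varphi^h_\mu(\omega,\eta)|\,|\hat u(\tau,\xi)|\,|\hat z(\tau',\xi')|\ls\mu^{-\kappa/2}
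\end{equation}
for $m=m_1:=\mu/\lambda$ with any signs, and for $m=m_2:=\min(1,\mu^{1/3}\ell/d)$ with equal signs. Recall that $\nrm{\varphi_\mu^h}_{L^2L^2}\ls\mu^{-s-1/2}$.

For $m_1$, \eqref{B2} gives the bound $(\mu/\lambda)K(\mu,\lambda)\mu^{-s-1/2}\le\mu^{1/2-s+\delta}$.

For $m_2$, \eqref{theta} gives
\[
m_2\ls\mu^{1/6}\Big(\frac{\ell}{d+\ell}\Big)^{1/2}\ls\frac{\mu^{1/6}\,\ell^{1/2}}{(1+\mu\theta^2)^{1/2}} .
\]
Note that $\theta\sim|\bP_\eta\xi'|/|\xi'|$, so the roles of $u$ and $z$ are symmetric. We may thus assume that $\ell^{1/2}$ is absorbed by $z$, which we then put in $L^2L^2$. For fixed $(\tau',\xi')$,
\[
\int_{|\eta|\le2\mu}\frac{d\omega\,d\eta}{\brk{\tau\mp|\xi|}^{2b}(1+\mu\theta^2)}\ls\mu^2\log\mu .
\]
By Cauchy--Schwarz, the left side of \eqref{acc} is $O(\mu^{7/6}(\log\mu)^{1/2}\mu^{-s-1/2})$. This equals $O(\mu^{-\kappa}(\log\mu)^{1/2})$, which proves the claim.

\step{Step 2: reduction to a single potential}
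In the half-wave components of $\cC^h$, the expression $\bP_{\xi'}[\hat\varphi^h_\mu,\hat u]$ appears with the coefficient
\[
-\tfrac12\big(1+|\xi|/|\xi'|\big)\ \text{ for equal signs},\qquad -\tfrac12\big(1-|\xi|/|\xi'|\big)\ \text{ for opposite signs}.
\]
Up to $O(m_1)$, these equal $-|\xi|/|\xi'|$ and $0$. Moreover $m_2=1$ outside $\Omega^\pm_\mu$. By Step 1, we are reduced to estimating \eqref{T} with $v\cdot\hat B_\mu$ replaced by the potential
\begin{equation}\label{pot}
v\cdot\hat B_\mu-\hat\varphi^h_\mu .
\end{equation}
Here $B$ is the first component of $\cI\cQ(U)$. On $\Omega^\pm_\mu$ we have $|\eta|\ge d>2$, so
\[
\hat B=\frac{\widehat{Q(A,A)}}{|\eta|^2-\omega^2}.
\]
By \eqref{onOmega},
\begin{equation}\label{prop}
\frac{\theta}{\big||\eta|^2-\omega^2\big|}\ls\frac{(d/\mu)^{1/2}}{\mu d}\ls\mu^{-5/3}.
\end{equation}

\step{Step 3: sources with a small symbol}
Decompose $P_\mu Q(A,A)$ according to the larger input frequency $\nu$, as we did for $\varphi$. If $\mu\sim\nu$, its symbol is $O(\mu)$. If $\mu\ll\nu$, the same is true of the term $2\bP[A^k,\pa_kA]=2\bP\pa_k[A^k,A]$.

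For these parts, put $u$ and $z$ in $L^\infty L^2$. By \eqref{KT} and \eqref{B3}, the frequency $\mu$ part of the product of the other two inputs has $L^1L^\infty$ norm $O(\mu\nu^{1-2s+2\delta})$. Together with \eqref{prop}, this gives the bound
\[
\mu^{-5/3}\cdot\mu\cdot\mu\nu^{1-2s+2\delta}\ls\nu^{-2\kappa+2\delta}.
\]

\step{Step 4: the cancellation}
What remains of $Q$ is $-\bP[A^k,\nabla A_k]$ with $\nu\gg\mu$. It involves exactly the same pairs of dyadic inputs as $\varphi^h_\mu$. Split these inputs into half-waves $u_1,u_2$ with signs $\iota_1,\iota_2$ and frequencies $\zeta_1+\zeta_2=(\omega,\eta)$. Put
\[
\rho=i\iota_2|\xi_2|\,\big[\hat u_1^k(\zeta_1),(\hat u_2)_k(\zeta_2)\big],\qquad v_2=\iota_2\xi_2/|\xi_2| .
\]
The integrand of $\hat\varphi$ is $-\rho/|\eta|^2$, and that of $\hat Q$ is $-\rho\,\bP_\eta v_2$. Apart from the symbol of $P_\mu$, the integrand of \eqref{pot} is therefore $\rho$ times
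\begin{equation}\label{identity}
\frac1{|\eta|^2}-\frac{\bP_\eta v\cdot v_2}{|\eta|^2-\omega^2}
=\frac1{|\eta|^2}\cdot\frac{(v\cdot\eta)^2-\omega^2}{|\eta|^2-\omega^2}+\frac{\bP_\eta v\cdot(v-v_2)}{|\eta|^2-\omega^2}.
\end{equation}
In this identity we used $\bP_\eta v\cdot v=1-(v\cdot\eta)^2/|\eta|^2$.

On $\Omega_\mu^\pm$ we have
\[
\omega=\pm(|\xi+\eta|-|\xi|)+O(\ell)=v\cdot\eta+O(\mu^2\theta^2/\lambda+\ell)=v\cdot\eta+O(\mu d/\lambda+\ell).
\]
So the first term on the right of \eqref{identity} is $|\eta|^{-2}O(\mu/\lambda+\ell/d)$. It does not depend on $\zeta_1,\zeta_2$ separately, nor on $\iota_1,\iota_2,\nu$. After integrating and summing in these variables, its contribution is $\hat\varphi_\mu^h$ times a symbol of size $O(m_1+m_2)$. This is covered by Step 1.

By \eqref{prop}, the second term is $O(\mu^{-5/3}|v-v_2|)$. Also $|(\omega,\eta)|\le5\mu$ by \eqref{onOmega}. Lemma \ref{lem:quad}, with $u_3=u$ and $u_4=z$, bounds its contribution by
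\[
\mu^{-5/3}\cdot\nu^{1-2s}\cdot\mu^{2+2\delta}\le\nu^{-2\kappa+2\delta}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{s:proof}
We first solve the equations for small data in the Coulomb gauge.

\begin{proposition}\label{prop:coulomb}
There is an analytic map $U_0\mapsto U\in\cX^{s,b}$, defined for small divergence-free $U_0\in\cH^s$ and vanishing at $0$, such that $U(0)=U_0$ and $U$ solves \eqref{YMC} for $|t|<2$. If $U_0\in H^\infty$, then $(A_0,A)$ is a smooth solution of \eqref{YM} for $|t|<2$.
\end{proposition}
\begin{proof}
For $(U,W)$ near $0$ in $\cX^{s,b}\times\cX^{r,1}$, set
\[
\cN(U,W)=\cQ(U)+\cC(U)+\cT(Z,U),\qquad Z:=W+\cI\cQ(U)-U .
\]
We can regroup this as
\[
\cN=\big(\cC-\cC^h\big)+\big(\cQ-\cT(U,U)\big)+\cT(W,U)+\big(\cC^h+\cT(\cI\cQ,U)\big).
\]
By Lemmas \ref{lem:C}--\ref{lem:W} and Proposition \ref{prop:main}, $\cN$ is an analytic map into $\cX^{s,b-1}$ which vanishes to second order. The same is true of $\cC$ as a map into $\cX^{r,0}$. By the implicit function theorem, the system
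\[
U=\cI\cN+\cL(U_0,\cN),\qquad W=\cI\cC(U)+\cL(U_0,\cN)
\]
has a unique small solution $(U,W)$, which depends analytically on $U_0$.

Subtracting the two equations gives $Z=-\cI\cT(Z,U)$. The Fourier transform of $\cT(Z,U)$ vanishes for $|\xi'|\le2$, and its value at $\xi'$ involves only frequencies $|\eta|\le|\xi'|/2$ of $Z$. By induction on the frequency, $Z=0$. Hence $\cN=\cQ+\cC$, and $U$ solves \eqref{YMC} by Lemma \ref{lem:lin}.

The solution map commutes with spatial translations. If $U_0\in H^\infty$, its translates depend smoothly on the translation parameter, and so do those of $U$. Thus $U\in C_tH^\infty$. At fixed time, $\nabla f$ and $\nabla A_0$ are analytic functions of $U(t)$ which commute with translations. So the equations give smoothness in $t$ by induction.

It remains to recover \eqref{YM}. The second and third equations of \eqref{YMC} say that $F_{0j}=\Pi_j+\pa_jf$. The first is then the Gauss law. The fourth says that $\D_0E_j-\D^kF_{kj}=\pa_jh$ for some $h(t)\in\dot H^1$. The Gauss law and the identity $\D^\alpha\D^\beta F_{\alpha\beta}=0$ give $\D^j\pa_jh=0$. This means $(1+\cR_A)h=0$, so $h=0$.
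\end{proof}

\begin{proposition}\label{prop:small}
There is an analytic map $\Phi$ from a neighbourhood of $0$ in $\cH^s$ to $C([-1,1];\cH^s)$ with the following property. If $(a,e)\in H^\infty$ satisfies \eqref{constraint}, then $\Phi(a,e)=(A,\pa_tA)$, where $A$ is a smooth temporal solution with data $(a,e)$.
\end{proposition}
\begin{proof}
Let $Y$ be the Hilbert space of matrix-valued $h\in L^6(\R^3)$ with $\nabla h\in H^s$. Since $s+1>3/2$, $Y$ is an algebra, and its elements multiply $H^s$ and $H^{s-1}$.

By the implicit function theorem, there is a small $\g$-valued $\chi\in Y$, analytic in $a$, such that $O_0=e^\chi$ makes
\[
a'=O_0aO_0^{-1}-\nabla O_0\,O_0^{-1}
\]
divergence-free. Indeed, the derivative of $(1-\bP)a'$ in $\chi$ at the origin is $-\nabla$, which is an isomorphism onto the curl-free fields in $H^s$. Apply Proposition \ref{prop:coulomb} to $U_0=(a',\bP(O_0eO_0^{-1}))$. Denote the resulting fields by $A_0'$, $A'$ and $E'=\Pi+\nabla f$.

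By Lemma \ref{lem:time}, $A_0'$ is small in $H^{b-1}_tY$. Since $b>1/2$, we have $H^b(\R)\cdot H^{b-1}(\R)\subset H^{b-1}(\R)$. The same holds for $Y$-valued functions, as one sees by taking the $Y$ norm of the Fourier transform in time. Let $\psi\in C_c^\infty$ equal $1$ on $[-2,2]$. The operator $g\mapsto\psi(t)\int_0^tg$ maps $H_t^{b-1}Y$ to $H_t^bY$. Therefore
\[
h=\psi(t)\int_0^t(1+h)A'_0\,dt'
\]
has a unique small solution $h\in H^b_tY\subset C_tY$, which is analytic in $A_0'$. The function $O=O_0^{-1}(1+h)$ satisfies $\pa_tO=OA_0'$ for $|t|<2$, and $O(0)=O_0^{-1}$. Define
\[
\Phi(a,e)=\big(OA'O^{-1}-\nabla O\,O^{-1},\ OE'O^{-1}\big).
\]
This map is analytic into $C([-1,1];\cH^s)$.

Now let $(a,e)\in H^\infty$ satisfy \eqref{constraint}. Then $U_0\in H^\infty$, again by translation invariance. The constraint and the uniqueness of $f$ give $E'(0)=O_0eO_0^{-1}$. The function $O$ is smooth and $G$-valued, and it transforms $(A_0',A')$ into a temporal solution with data $(a,e)$.
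\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lwp}]
\step{Step 1: localization of the data}
Let $\Sigma=\{3\le|x|\le4\}$. We use a right inverse of the divergence of the type constructed by Oh--Tataru \cite{OT}. Choose finitely many unit vectors $n_i$ and functions $\chi_i\in C_c^\infty$, with $\sum\chi_i=1$ near $\Sigma$. Choose also $\omega_i\in C^\infty(S^2)$ of integral $1$. We arrange that $\chi_i$ and $\omega_i$ are supported within angle $\pi/4$ of $n_i$. For $k$ supported in $\Sigma$, put
\[
Sk=\sum_i\Big(\omega_i\big(\tfrac{x}{|x|}\big)\frac{x}{|x|^3}\Big)*(\chi_ik).
\]
Then $\dv Sk=k$, and $Sk=0$ for $|x|<3$. The kernels have Fourier transform $O(|\xi|^{-1})$ and $k$ has compact support. Hence $\nrm{Sk}_{H^{\sigma+1}}\ls\nrm k_{H^\sigma}$ for every $\sigma$.

Let $\chi\in C_c^\infty(\{|x|<4\})$ equal $1$ for $|x|\le3$. Suppose that $(a,e)\in\cD^s\cap H^\infty$ and that $(\chi a,\chi e)$ is small in $\cH^s$. Solve
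\[
k+[\chi a^j,(Sk)_j]=-\pa^j(\chi e_j)-[\chi a^j,\chi e_j]
\]
by a Neumann series, among the $k\in H^{s-2}$ supported in $\Sigma$. The equation shows inductively that $k\in H^\infty$. So $(\chi a,\chi e+Sk)$ is a small element of $\cD^s\cap H^\infty$. It equals $(a,e)$ for $|x|<3$, and it is a Lipschitz function of $(\chi a,\chi e)\in\cH^s$.

\step{Step 2: smooth data of any size}
Let $(a,e)\in\cD^s\cap H^\infty$ have norm less than $R$. For $T\le1$, the rescaled data $(Ta(T\cdot),T^2e(T\cdot))$ have norm $O(T^{s-1/2}R)$ in $\dot H^s\times H^{s-1}$. Multiplication by any translate of $\chi$ maps $\dot H^s$ to $H^s$. So if $T=T(s,R,G)$ is small, Step 1 applies to the rescaled data around every $y\in\mathbb Z^3$.

Apply $\Phi$ to each of the localized data sets. By uniqueness in light cones, the resulting smooth solutions agree on the overlaps of the regions $\{|x-y|<3-|t|,\ |t|\le1\}$. They define a classical solution on $[-1,1]\times\R^3$.

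The $\cH^s$ norm is equivalent to the $\ell^2$ sum over $y$ of the norms of smooth unit-scale localizations, and $\Phi$ is Lipschitz near $0$. Undoing the scaling, we find that the classical flow is Lipschitz from the smooth data of norm less than $R$ into $C([-T,T];\cH^s)$.

\step{Step 3: density}
Let $(a,e)\in\cD^s$, let $(a_n,e_n)$ be its mollifications, and let $k_n=\dv e_n+[a_n^j,(e_n)_j]$. By the last assertion of Lemma \ref{lem:phi}, $\nabla\Delta^{-1}k_n\to0$ in $H^{s-1}$. Since $-1/6>s-1$, the same assertion lets us fix a large $\lambda$ for which
\[
w_n+P_{>\lambda}\nabla\Delta^{-1}[a_n^j,(w_n)_j]=-\nabla\Delta^{-1}k_n
\]
can be solved by a Neumann series, with $w_n\to0$ in $H^{s-1}$. For the pair $(a_n,e_n+w_n)$, the left side of \eqref{constraint} is $k_n'=P_{\le\lambda}[a_n^j,(w_n)_j]$. This tends to $0$ in $\dot H^{-1}$.

Let $\D=\nabla+[a_n,\cdot\,]$. Kato's inequality gives $\nrm h_{L^6}\ls\nrm{\D h}_{L^2}$. As $a_n$ is bounded in $L^3$, it follows that $\nrm{\D h}_{L^2}\sim\nrm{\nabla h}_{L^2}$ uniformly in $n$. By Lax--Milgram, we can solve $\D^j\D_jh_n=-k_n'$ with $\D h_n\to0$ in $L^2$. Both $w_n$ and $\D h_n$ lie in $H^\infty$ by elliptic regularity. Thus $(a_n,e_n+w_n+\D h_n)\in\cD^s\cap H^\infty$ converges to $(a,e)$.

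The Lipschitz map of Step 2 therefore extends uniquely. The limits solve \eqref{YM}, because the products $A\,\pa A$ and $A^3$ depend continuously on $(A,\pa_tA)\in\cH^s$ as distributions when $s>1/2$.
\end{proof}

The ill-posedness below $2/3$ is deduced from the analyticity of the flow just above $2/3$.

\begin{proof}[Proof of Theorem \ref{thm:ill}]
Choose $s=2/3+\kappa$ with $5\kappa<\frac13-\frac\sigma2$. Let $\lambda\to\infty$, and put
\[
\mu=\lambda^{1/2-\kappa},\qquad \epsilon=\lambda^{-2/3-4\kappa}.
\]
Fix $T_1,T_2\in\g$ with $[T_1,T_2]\ne0$. Fix also $\phi\in C_c^\infty(\{|x|<1\})$ with $\nrm\phi_{L^2}=1$. Define
\[
\Psi=(i\lambda)^{-1}(\pa_3,0,-\pa_1)\big(e^{i\lambda x_3}\mu^{3/2}\phi(\mu x)\big),\qquad a=(\operatorname{Re}\Psi)T_1+(\operatorname{Im}\Psi)T_2 .
\]
Then $\dv a=0$ and $\nrm a_{H^\alpha}\ls\lambda^\alpha$ for $0\le\alpha\le1$. Every multiple of $(a,0)$ satisfies \eqref{constraint}.

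\step{Step 1: expansion of the solution}
Let $A$ be the solution with data $(\epsilon a,0)$. Since $\epsilon\lambda^s\to0$, Proposition \ref{prop:small} gives
\[
A=\epsilon A^{(1)}+\epsilon^2A^{(2)}+O(\epsilon^3\lambda^{3s})\quad\text{in }C([-1,1];H^s).
\]
We compare powers of $\epsilon$ in the evolution equation and in the Gauss law. This gives $A^{(1)}=\cos t|\nabla|\,a$ and
\[
\dv A^{(2)}(1)=-\int_0^1[A^{(1)j},\pa_tA^{(1)}_j]\,dt=-[T_1,T_2]\int_0^1\operatorname{Im}(\bar w\cdot\pa_tw)\,dt,
\]
where $w=\cos t|\nabla|\,\Psi$.

\step{Step 2: the second iterate}
Let $\mathbf e_1,\mathbf e_3$ be coordinate vectors. Since $\mu^2/\lambda\to0$, we have $|\lambda\mathbf e_3+\mu y|=\lambda+\mu y_3+o(1)$ for each fixed $y$. Put
\[
w_\pm=e^{i\lambda(x_3\pm t)}\mu^{3/2}\phi(\mu(x\pm t\mathbf e_3))\,\mathbf e_1 .
\]
By Plancherel and dominated convergence,
\[
w=\tfrac12(w_++w_-)+o(1),\qquad \lambda^{-1}\pa_tw=\tfrac i2(w_+-w_-)+o(1)
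\]
in $L^2_x$, uniformly for $|t|\le1$. Hence
\[
\operatorname{Im}(\bar w\cdot\pa_tw)=\tfrac\lambda4\big(|w_+|^2-|w_-|^2\big)+o(\lambda)\quad\text{in }L^1_x .
\]
Let $h(x)=h_1(\mu x_1,\mu x_2)h_2(x_3)$, where $h_1,h_2\in C_c^\infty$, $h_1=1$ on the unit disc, and $h_2(x_3)=-x_3$ on $[-2,2]$. Then $\int|w_\pm|^2h\,dx=\pm t+o(1)$, so
\[
\int_0^1\!\!\int\operatorname{Im}(\bar w\cdot\pa_tw)\,h\,dx\,dt=\tfrac\lambda4+o(\lambda).
\]

\step{Step 3: the lower bound}
We have $\nrm h_{L^2}\ls\mu^{-1}$ and $\nrm h_{\dot H^1}\ls1$. So $\nrm{\nabla h}_{\dot H^{-\alpha}}\ls\mu^{-\alpha}$ for $0\le\alpha\le1$. Since $\dv A^{(1)}=0$, we obtain
\[
\mu^{-\sigma}\nrm{A(1)}_{\dot H^\sigma}\gtrsim\Big|\int h\,\dv A(1)\,dx\Big|\ge c\,\epsilon^2\lambda-C\mu^{-s}\epsilon^3\lambda^{3s}.
\]
The last term is negligible, because $\epsilon\lambda^{3s-1}\mu^{-s}=\lambda^{-(3/2-s)\kappa}\to0$. Put $m=\epsilon\lambda^\sigma$, so that $m\to0$. We have shown that
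\begin{equation}\label{ratio}
\nrm{A(0)}_{H^\sigma}\ls m,\qquad \frac{\nrm{A(1)}_{\dot H^\sigma}}{m}\gtrsim\epsilon\lambda^{1-\sigma}\mu^\sigma\ge\lambda^{\frac13-\frac\sigma2-5\kappa}\to\infty .
\end{equation}

\step{Step 4: amplification}
If $\sigma>1/2$, replace $A$ by $RA(Rt,Rx)$, where $R^{\sigma-1/2}m=c\,\varepsilon$ for a small constant $c$. Then $R\to\infty$. The new data have $H^\sigma$ norm at most $\varepsilon$ and are supported in $\{|x|\le1/R\}$. By \eqref{ratio}, the norm at time $1/R$ tends to infinity.

If $\sigma\le1/2$, rescale instead by the fixed factor $R=1/\varepsilon$. Then add $n$ widely separated translates of the solution. Their supports are disjoint for $0\le t\le\varepsilon$, so the sum is again a solution. Both norms are multiplied by a factor comparable to $\sqrt n$. Choose $n$ so that $\sqrt n\,m$ is comparable to a small constant depending on $\varepsilon$, and use \eqref{ratio}.
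\end{proof}

\end{document}
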